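\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\per}{per}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\tG}{\mathsf G}
\newcommand{\fil}{\mathsf{fill}}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\newcommand{\lc}{\langle}
\newcommand{\rc}{\rangle}

\begin{document}
\title[The Friedlander--Milnor conjecture in degree four]{Linear isoperimetric inequalities and the Friedlander--Milnor conjecture in degree four}
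\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Friedlander--Milnor conjecture in degrees at most four for every complex reductive group with no factor of type $G_2$, in particular for $SL_2(\CC)$, together with its analogue over other algebraically closed fields. We also show that the conjecture is equivalent, in every characteristic, to a linear isoperimetric inequality in the bar complex.
\end{abstract}
\maketitle

\section*{Introduction}
Let $k$ be an algebraically closed field, $l$ a prime different from its characteristic, and $G$ a connected reductive group over $k$.

\smallskip
\noindent\textbf{Friedlander's conjecture \cite{FM}:} The natural map
\[
H^n_{\text{\'et}}(BG,\Z/l)\longrightarrow H^n(G(k),\Z/l)
\]
to the cohomology of the discrete group $G(k)$ is bijective.
\smallskip

For $k=\CC$ this is Milnor's conjecture \cite{Mi} for the Lie group $G(\CC)$. Beke \cite{Be} translated it into a metric statement about the bar complex with coefficients in $\Z/l$. The \emph{size} $\|c\|$ of a chain is the number of its nonzero coefficients. For a boundary $b$, the \emph{filler norm} $\|b\|_\fil$ is the least size of a chain with boundary $b$. Let $\tG$ be the split form of $G$ over $\Z$, and consider these conditions in degree $n$.

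\smallskip
\noindent$(\mathsf I_p)$, for a prime $p$: the $n$-boundaries of $\tG(\overline\FF_p)$ of any given size have bounded filler norm.

\noindent$(\mathsf I_0)$: for each size there is a single such bound, valid for $\tG(\overline\FF_q)$ for all sufficiently large primes $q$.
\smallskip

Theorems A and B of \cite{Be} say that $(\mathsf I_p)$ implies the conjecture in degree $n$ over all algebraically closed fields of characteristic $p\geq0$. They give the converse for $p>0$, and for $p=0$ under a hypothesis on the homology of a maximal torus. They do not establish the inequality in any new case. Our main result does.

\smallskip
\noindent\textbf{Theorem A.} Friedlander's conjecture holds for $G$\\
$\bullet$ in degrees $n\leq3$, without restriction;\\
$\bullet$ in degree $4$, if $G$ has no simple factor of type $G_2$ and, when $k$ has characteristic $2$, is simply laced;\\
$\bullet$ in degree $5$, if all simple factors of $G$ are simply laced of rank at least $2$.
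\smallskip

The central new case is degree $4$ for $SL_2$. It gives
\[
H_4(SL_2(\CC),\Z/l)\cong\Z/l\qquad\text{for every prime }l.
\]

The second theorem sharpens Beke's equivalence, taken in all degrees up to $n$ at once. The hypothesis on the torus disappears and the bound becomes linear. A linear bound is best possible, since $\|b\|\leq(n+2)\|b\|_\fil$.

\smallskip
\noindent\textbf{Theorem B.} Fix $\tG$, $l$, $n$ and a characteristic $p\geq 0$ with $p\neq l$. The following are equivalent.
\begin{enumerate}
\item[(a)] Friedlander's conjecture holds for $\tG$ in degrees $\leq n$ over all algebraically closed fields of characteristic $p$.
\item[(b)] For some uncountable algebraically closed $K$ of characteristic $p$, the groups $H_j(\tG(K),\Z/l)$, $j\leq n$, have smaller cardinality than $K$.
\item[(c)] There is a constant $\kappa$ such that $\|b\|_\fil\leq\kappa\|b\|$ for all boundaries $b$ of degree $\leq n$ of $\tG(k)$. Here $k$ is any algebraically closed field of characteristic $p$ or, if $p=0$, also of any sufficiently large characteristic.
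\item[(d)] $(\mathsf I_p)$ holds in degrees $\leq n$.
\end{enumerate}
\smallskip

Thus the linear inequality holds unconditionally in the cases of Theorem A. The main ingredient of that theorem concerns the Steinberg module $\St$ of $GL_3(k)$, with coefficients in $\Z/l$.

\smallskip
\noindent\textbf{Theorem C.} $H_1(GL_3(k),\St\otimes\St)$ is finite.
\smallskip

The conjecture in all degrees is not proved here. Section~\ref{big} says what is missing.

\textsl{Conventions.} We write $\FF=\Z/l$, and homology has coefficients in $\FF$ unless others are shown. From Section~\ref{build} on, algebraic groups are identified with their discrete groups of $k$-points.

\section{Heuristic}
By Theorem B it is enough to show that homology groups are finite. The stable homology of $GL_m(k)$ is finite by Suslin's work. So, up to a finite group, $H_4(GL_2(k))$ must die under stabilization. The square of the Tits building shows that only $H_1(GL_3(k),\St\otimes\St)$ can kill it.

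Elements of $\St\otimes\St$ behave like iterated integrals of length three, and classes in $H_1$ like their values. Up to finite groups, these values are combinations of values of one function $\Li$ on $\PP^1(k)$, an abstract trilogarithm. The true trilogarithm satisfies
\[
\Li_3(t^l)=l^2\sum_{\zeta^l=1}\Li_3(\zeta t),
\]
and the right side vanishes modulo $l$. The difficulty is to obtain such an identity for $\Li$, about which we know only what linear algebra provides. Linear algebra lets us expand $\Li(f(t))$ when the rational function $f$ has degree at most two, and this gives Goncharov's $22$-term relation. We then place any $f$ of higher degree in a $22$-term relation whose other $21$ arguments have smaller degree. Induction reaches $f=t^l$.

\textsl{Historical remarks.} The conjecture is known over $\overline\FF_p$ \cite{FM}, and for $GL_\infty$ \cite{S1,S2}. For degrees $\leq3$ and the groups $SL_2$ and $GL_m$, see \cite{DS,Sa,Kn}. Mirzaii \cite{Mz} treated $H_4(GL_3)$. The best range I know for $GL_m$ is due to Galatius, Kupers and Randal-Williams \cite{GKR}, who prove $H_j(GL_m(k),GL_{m-1}(k))=0$ for $j<5m/3$. This covers $GL_2$ in degrees $\leq3$ and $GL_3$ in degrees $\leq5$. Morel \cite{Mo} announced the conjecture for some groups of small rank, including $SL_2$. As far as I know that argument has not been completed, and later work such as \cite{RW} treats $SL_2$ as open. We do not use it.

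The use of $\St\otimes\St$ comes from \cite{GKR}. Its description by iterated integrals, and its decomposition relative to a linear functional, come from \cite{CRR} and \cite{KRS}; the latter relates its first homology to polylogarithms, with rational coefficients. We prove the forms we need modulo $l$. The $22$-term relation is from \cite{Go}. We use the symmetric form in \cite{Ga}, where it is shown to be equivalent to a degree two case of Wojtkowiak's equation \cite{Wo}. The model for the induction on degree is the argument of Dupont and Sah \cite{DS} for the dilogarithm. The step that is new, to my knowledge, is Proposition~\ref{lower}. Section~\ref{lin} combines Beke's compactness argument with a version of Suslin's universal homotopies \cite{S2}; see \cite[Ch.~5]{Kn} for related rigidity criteria.

\section{From small homology to linear isoperimetric inequalities}\label{lin}
Let $C_j$ and $B_j$ be the chains and boundaries of the bar complex of a group, and $\partial$ its differential. Let $\Pi(j,s,m,N)$ be the statement: there are $m$ cycles of degree $j$ and size $\leq s$ such that every $j$-cycle of size $\leq s$ differs from one of them by the boundary of a chain of size $\leq N$.

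\begin{lemma}\label{homotopy}
Given $n$ and functions $m(j,s)$, $N(j,s)$, there are integers $s_1,\dots,s_n$ and $\kappa$ with the following property. If a group satisfies $\Pi(j,s_j,m(j,s_j),N(j,s_j))$ for $1\leq j\leq n$, then $\|b\|_\fil\leq\kappa\|b\|$ for all its boundaries of degree $\leq n$.
\end{lemma}

\begin{proof}
``Bounded'' will mean bounded in terms of $n$ and the two functions. We construct linear maps $h_j\colon C_j\to C_{j+1}$ and $r_j\colon C_j\to C_j$ with
\[
\mathrm{id}-r_j=\partial h_j+h_{j-1}\partial,
\]
such that $h_j$ takes basis elements to chains of bounded size and $r_j$ has bounded rank. Start with $h_{-1}=h_0=0$ and $r_0=\mathrm{id}$.

Suppose $h_j$ and $r_j$ are given. For a basis element $g$ of $C_{j+1}$ we have $r_j\partial g=\partial(g-h_j\partial g)$. So $r_j(B_j)$ has a basis of boundedly many elements, each with a filler of bounded size. Hence there is a linear map $e_j\colon r_j(B_j)\to C_{j+1}$ with $\partial e_j=\mathrm{id}$, all of whose values have bounded size. Then
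\[
z(g)=g-h_j\partial g-e_jr_j\partial g
\]
is a cycle of bounded size; let $s_{j+1}$ be the bound. If $j<n$, use $\Pi$ to write $z(g)=z_0(g)+\partial h_{j+1}(g)$, with $z_0(g)$ in a list of bounded length and $h_{j+1}(g)$ of bounded size. Put $r_{j+1}(g)=z_0(g)+e_jr_j\partial g$. This completes the construction.

A boundary $b\in B_j$, $j\leq n$, has the filler $h_jb+e_jr_jb$. For $b\neq0$ its size is at most a bounded multiple of $\|b\|$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The \'etale cohomology of $BG$ is finite in each degree, so (a) implies (b). Clearly (c) implies (d), and (d) implies (a) by \cite[Theorems A and B]{Be}.

Assume (b), and fix $j\leq n$ and $s$. The $j$-cycles of $\tG(K)$ of size $\leq s$ are parametrized by a constructible set. Choose one such cycle $z_\alpha$ in each homology class that contains one. The subsets
\[
\{z\;:\;z-z_\alpha\text{ has a filler of size}\leq N\}
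\]
are constructible, they cover the set, and there are fewer of them than elements of $K$. Hence finitely many of them cover \cite[Lemma 5.1]{Be}. So $\tG(K)$ satisfies $\Pi(j,s,m(j,s),N(j,s))$ for suitable functions $m$ and $N$.

Lemma~\ref{homotopy} needs only $n$ of these statements, and each is a first-order sentence in the language of rings. They therefore hold over all algebraically closed fields of characteristic $p$. If $p=0$, they also hold over those of sufficiently large characteristic. This gives (c).
\end{proof}

\section{From Steinberg modules to Friedlander's conjecture}\label{build}
In this section we prove the first part of Theorem A, and deduce the other two from Theorem C. By Theorem B, applied with $k$ uncountable, it suffices to prove that the homology groups in question are finite. We work \emph{modulo finite groups}, that is, in the quotient of the category of $\FF$-vector spaces by the finite ones.

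A connected unipotent group is an iterated extension of copies of $k$, so its reduced homology vanishes. A torus has finite homology in each degree. Let $G_i$ be the simply connected covers of the simple factors of $G$. Then $G$ is the quotient of the product of the $G_i$ and a torus by a finite central subgroup. The K\"unneth formula and the Hochschild--Serre spectral sequence give:

\smallskip
\noindent$(*)$ $H_j(G)$ is finite for all $j<n$ if and only if the same holds for each $G_i$. In that case, if $n>0$, then $H_n(G)=\bigoplus_iH_n(G_i)$ modulo finite groups.
\smallskip

Let $r\geq1$ be the semisimple rank of $G$. Let $T_a=\bigoplus\FF[G/P]$, summed over the standard parabolic subgroups of corank $a$, so that $T_0=\FF$. This is the augmented chain complex of the Tits building. By the Solomon--Tits theorem its only homology is the Steinberg module $\St$, in degree $r$. Put $\cS_G=\St\otimes\St$ and $\cS_m=\cS_{GL_m}$. There is a spectral sequence
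\[
E^1_{a,b}=H_b\big(G,(T\otimes T)_a\big)\ \Longrightarrow\ H_{a+b-2r}(G,\cS_G).
\]
The group $G$ has finitely many orbits on pairs of parabolic subgroups. Each stabilizer $P\cap P'$ is the semidirect product of a Levi subgroup $L$ of $G$ and a connected unipotent group. So $E^1_{0,b}=H_b(G)$, and for $a>0$ the term $E^1_{a,b}$ is a finite sum of groups $H_b(L)$ with $L$ a proper Levi subgroup. The differential $d^1$ is a signed sum of maps induced by inclusions and conjugations.

\begin{lemma}\label{row}
Suppose $H_j(L)$ is finite for all $j<n$ and all Levi subgroups $L$, including $G$. Then, modulo finite groups:
\begin{enumerate}
\item[(i)] $E^1_{1,n}\to H_n(G)$ is onto if $H_{n-2r}(G,\cS_G)$ is finite, in particular if $n<2r$;
\item[(ii)] $E^1_{2,n}\to E^1_{1,n}\to H_n(G)$ is exact if $H_{n+1-2r}(G,\cS_G)$ is finite;
\item[(iii)] $H_j(G,\cS_G)$ vanishes for $j<n-2r$.
\end{enumerate}
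\end{lemma}

\begin{proof}
The rows $b<n$ are finite, which gives (iii). No higher differential leaves $E_{0,n}$ or $E_{1,n}$, and those that arrive come from the finite rows. So $E^2_{0,n}$ and $E^2_{1,n}$ survive modulo finite groups.
\end{proof}

We quote three results.

\smallskip
\noindent(1) For $m\geq n$, the stabilization $H_n(GL_m)\to H_n(GL_{m+1})$ is bijective \cite{S3}, and this stable group is finite \cite{S1,S2}.

\noindent(2) $H_0(GL_m,\cS_m)\cong\FF$ \cite[Theorem C]{GKR}.

\noindent(3) In characteristic $\neq2$, the map $H_j(O_m,\Z)\to H_j(O_{m+1},\Z)$ is bijective for $j<m$ and onto for $j=m$ \cite{Ca}.

\begin{lemma}\label{descend}
Let $m_0\geq2$ and $n\geq1$. Suppose $H_j(GL_m)$ is finite for all $m$ and all $j<n$. Suppose $H_j(GL_m,\cS_m)$ is finite whenever $m>m_0$ and $j\leq n+3-2m$. Then $H_n(GL_m)$ is finite for all $m\geq m_0$.
\end{lemma}

\begin{proof}
Work modulo finite groups. By (1), it suffices to show that the stabilization $\iota\colon H_n(GL_{m_0})\to H_n(GL_m)$ is an isomorphism for every $m>m_0$. We use induction on $m$.

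For a proper Levi subgroup $L=\prod GL_{m_i}$ we have $H_n(L)=\bigoplus H_n(GL_{m_i})$. Define $\rho_L\colon H_n(L)\to H_n(GL_{m_0})$ to be stabilization on the summands with $m_i\leq m_0$, and its inverse on the others. The maps $\rho_L$ are compatible with inclusions and conjugations of Levi subgroups, and $\iota\rho_L$ is induced by $L\subset GL_m$. Indeed, these assertions can be checked on the images of blocks $GL_a\subset L$ with $a\leq m_0$, which generate $H_n(L)$.

Together the $\rho_L$ give a map $\rho\colon E^1_{1,n}\to H_n(GL_{m_0})$ with $\iota\rho=d^1$. It is onto, as $L=GL_{m-1}\times GL_1$ occurs. It kills the image of $E^1_{2,n}$, because the boundary of a basis element of $(T\otimes T)_2$ is the difference of two basis elements. By Lemma~\ref{row}(i) and (ii), $H_n(GL_m)$ is the cokernel of $E^1_{2,n}\to E^1_{1,n}$. Hence $\iota$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem A in degrees $n\leq3$]
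Use induction on $n$. Lemma~\ref{descend} applies with $m_0=2$, since its second hypothesis involves only $j\leq0$ and follows from (2). By $(*)$ this settles semisimple rank one. For $r\geq2$ we have $n<2r$, so Lemma~\ref{row}(i) allows induction on $r$.
\end{proof}

Lemma~\ref{row}(iii), with $n=4$, now gives a fact needed for Theorem C.

\begin{cor}\label{wt2}
$H_j(GL_2,\cS_2)$ is finite for $j\leq1$.
\end{cor}

\begin{proof}[Proof of Theorem A in degrees $4$ and $5$, assuming Theorem C]
Let $n=4$. By (2) and Theorem C, Lemma~\ref{descend} applies with $m_0=2$. This settles type $A$. Suppose the characteristic is not $2$. Then $SO_4$ has type $A_1\times A_1$, so $O_4$ has finite homology in degrees $\leq4$. By (3) the same holds for $O_5=SO_5\times\{\pm1\}$, which settles type $B_2$. For $r\geq3$ we have $4<2r$. The class of groups in the statement is closed under passing to Levi subgroups, so Lemma~\ref{row}(i) and $(*)$ allow induction on $r$.

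Let $n=5$. By (2), Lemma~\ref{descend} applies with $m_0=3$, so $H_5(SL_3)$ is finite. For any simply laced group, $H_5$ is generated, modulo finite groups, by the images of $H_5(SL_2)$ under the homomorphisms attached to the roots. This is clear in types $A_1$ and $A_2$, and follows in general by induction from $(*)$ and Lemma~\ref{row}(i). If no factor has rank one, every root lies in a subsystem of type $A_2$. Each of these homomorphisms then factors through $SL_3$.
\end{proof}

\section{Integrable words}
Let $U$ be a finite-dimensional $k$-vector space. A \emph{letter} is a line in $U$, often named by a vector spanning it. A \emph{word} of weight $w$ is an $\FF$-linear combination of \emph{monomials} $[a_1|\cdots|a_w]$ in the letters. The bracket is extended multilinearly to formal combinations of letters.

A word $\sum c_{ab}[a|b]$ is \emph{integrable} if, for every plane $W\subset U$,
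\[
\sum_{a,b\subset W}c_{ab}\big((a)-(b)\big)=0
\]
as a formal combination of letters. A word of weight three is integrable if the coefficient of each first letter, and of each last letter, is an integrable word of weight two. The \emph{shuffles} are
\[
a\sh b=[a|b]+[b|a],\qquad a\sh[b|c]=[a|b|c]+[b|a|c]+[b|c|a].
\]
The first is integrable, and so is $a\sh\theta$ for integrable $\theta$ of weight two.

A linear map $\phi\colon U\to U'$ acts on words letter by letter, deleting any monomial with a letter in $\ker\phi$. This action $\phi_*$ preserves integrability. Indeed, each plane either maps injectively or has all its surviving letters mapped to a single letter.

Call a word of weight three \emph{null} if it is a combination of shuffles and cubes $[a|a|a]$. Write $\equiv$ for congruence modulo null words.

\begin{lemma}\label{null}
A word is null if and only if it is killed by the linear map
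\[
\delta[a|b|c]=(a\wedge b)\otimes c-(b\wedge c)\otimes a,
\]
the exterior and tensor products being taken in the $\FF$-space on the letters.
\end{lemma}

\begin{proof}
The map $\delta$ kills shuffles and cubes. The shuffle relations give $[a|b|c]\equiv[c|b|a]$ and $[a|b|a]\equiv-2[b|a|a]$. So, modulo null words, the monomials in three distinct letters $a,b,c$ are spanned by $[a|b|c]$ and $[b|a|c]$, and those in $a,a,b$ by $[b|a|a]$. These generators have independent images under $\delta$.
\end{proof}

\begin{lemma}\label{steinberg}
For $m=2,3$, the module $\cS_m$ is isomorphic to the module of integrable words of weight $m$ on $k^m$ in whose monomials the letters are linearly independent.
\end{lemma}

\begin{proof}
Let $m=3$. Then $\cS_3$ is the kernel of
\[
\St\otimes\FF[\text{flags}]\longrightarrow(\St\otimes\FF[\text{planes}])\oplus(\St\otimes\FF[\text{lines}]).
\]
The classes of the apartments containing a given flag form a basis of $\St$. So the source has a basis indexed by the monomials $[a|b|c]$ with independent letters: take the apartment class $\mathsf a(a,b,c)$ tensored with the flag $a\subset a+b$.

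For a fixed plane $W$, the same basis shows that $\St$ is the direct sum, over the lines $c\not\subset W$, of copies of the Steinberg module of $W$. Here $\mathsf a(a,b,c)$ corresponds to $(a)-(b)$. Likewise, for a fixed line $a$, it is the direct sum of the Steinberg modules of the planes not containing $a$, and $\mathsf a(a,b,c)$ corresponds to $(b)-(c)$. So the two components of the map express the two integrability conditions. For $m=2$, identify $[a|b]$ with $((a)-(b))\otimes(a)$.
\end{proof}

For independent vectors $v_i$, write $v_{ij}$ for the vector $v_i-v_j$, and put
\begin{align*}
I(v_1,v_2)&=[v_1|v_2]+[v_2|v_{12}]-[v_1|v_{12}],\\
I(v_1,v_2,v_3)&=[I(v_1,v_2)|v_3]+[I(v_2,v_3)-I(v_1,v_3)|v_{12}]\\
&\qquad+[I(v_1,v_3)-I(v_1,v_2)|v_{23}].
\end{align*}
The first word is integrable. In the second, the coefficients of the last letters are therefore integrable. The coefficients of the first letters $v_1,v_2,v_3$ are
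\[
I(v_2,v_3)+I(v_{13},v_{12})-v_{12}\sh v_3,\qquad v_{12}\sh v_3-v_{12}\sh v_{23},\qquad I(v_{13},v_{23}).
\]
So the second word is integrable too. All monomials in both have independent letters. For arbitrary vectors, define $I$ by applying $\phi_*$ to the independent case.

Fix a nonzero $h\in U^*$. Call a letter \emph{horizontal} if it lies in $\ker h$, and \emph{vertical} otherwise. Name each vertical letter by its vector $v$ with $h(v)=1$. Let $\eta^h$ be the part of a word $\eta$ involving only horizontal letters.

\begin{lemma}\label{decomp}
An integrable word of weight three is uniquely of the form
\[
\eta=\sum c_{v_1v_2v_3}\,I(v_1,v_2,v_3)+\sum c_{uv_1v_2}\,u\sh I(v_1,v_2)+\sum_v v\sh\theta_v+\eta^h.
\]
Here $v$ and the $v_i$ are vertical, $u$ is horizontal, and the $\theta_v$ are integrable words in horizontal letters. The scalar $c_{v_1v_2v_3}$ is the coefficient of $[v_1|v_2|v_3]$ in $\eta$. If all monomials of $\eta$ have independent letters, the same holds for each summand.

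In weight two, similarly, $\eta=\sum c_{v_1v_2}I(v_1,v_2)+\sum c_{uv}\,u\sh v+\eta^h$.
\end{lemma}

\begin{proof}
Every monomial of $I(v_1,v_2,v_3)$ begins with a vertical letter, and all but $[v_1|v_2|v_3]$ contain a horizontal one. The same is true in weight two. Subtract the first sum from $\eta$.

Suppose that what remains has at most $j$ vertical letters in each monomial, where $j$ is $1$ or $2$. Consider a monomial with exactly $j$, in which a vertical $v$ is adjacent to a horizontal $u$. All letters of the plane $u+v$ other than $u$ are vertical. So the coefficient of $(v)$ in the integrability condition for this plane says that interchanging $u$ and $v$ does not change the coefficient of the monomial.

For $j=2$, the part with two vertical letters is thus a combination of words $u\sh[v_1|v_2]$. It is removed by subtracting the second sum. For $j=1$, the part with one vertical letter is $\sum v\sh\theta_v$, where $\theta_v$ is the coefficient of the first letter $v$, hence integrable. The three sums have no purely horizontal monomials, so the remainder is $\eta^h$. Uniqueness and the assertion on independence are clear from this procedure. Weight two is the same.
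\end{proof}

Let $\Aff_m\subset GL_m$ be the stabilizer of a nonzero functional $h$. It acts simply transitively on the bases consisting of vectors with $h(v)=1$. For $\eta\in\cS_m$ we have $\eta^h=0$. So Lemma~\ref{decomp} gives
\[
\cS_2\cong\FF[\Aff_2]\oplus\Ind_{k^\times}^{\Aff_2}\FF,\qquad
\cS_3\cong\FF[\Aff_3]\oplus\Ind_{k^\times}^{\Aff_3}\FF\oplus\Ind_{GL_2}^{\Aff_3}\cS_2.
\]
Shapiro's lemma and Corollary~\ref{wt2} yield:

\begin{cor}\label{aff}
$H_0(\Aff_2,\cS_2)$ and $H_1(\Aff_3,\cS_3)$ are finite.
\end{cor}

\section{From periods to the trilogarithm}
Let $V=k^3$ and $X=V^*\setminus\{0\}$, and let $\FF[X]^0$ be the kernel of the augmentation of $\FF[X]$. For a $GL_3$-module $N$ put $Q(N)=H_0(GL_3,N\otimes\FF[X]^0)$. There is an exact sequence
\[
H_1(\Aff_3,N)\to H_1(GL_3,N)\to Q(N)\to H_0(\Aff_3,N).
\]

Let $\mathcal D=\Ind_{GL_1\times GL_2}^{GL_3}\cS_2$. It maps to $\cS_3$ by the shuffle product. The group $H_1(GL_3,\mathcal D)$ is finite by Corollary~\ref{wt2}. So is
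\[
H_0(\Aff_3,\mathcal D)=H_0(GL_1\times GL_2,\cS_2\otimes\FF[X]),
\]
by Corollary~\ref{aff}: there are three orbits on $X$, and each stabilizer contains a copy of $\Aff_2\subset GL_2$. Hence $Q(\mathcal D)$ is finite. By Corollary~\ref{aff} again, \emph{Theorem C will follow if}
\[
M=\operatorname{coker}\big(Q(\mathcal D)\to Q(\cS_3)\big)
\]
\emph{is finite.}

For $\omega\in\cS_3$ and $h_0,h_1\in X$, let $\per(\omega;h_0,h_1)\in M$ be the class of $\omega\otimes((h_1)-(h_0))$. These \emph{periods} span $M$. They are linear in $\omega$, invariant under $GL_3$, and zero on the image of $\mathcal D$. They satisfy
\begin{equation}\label{cocycle}
\per(\omega;h_0,h_1)+\per(\omega;h_1,h_2)=\per(\omega;h_0,h_2).
\end{equation}
Scalar matrices act trivially on $\cS_3$, so $\lambda\mapsto\per(\omega;h,\lambda h)$ is a homomorphism $k^\times\to M$. It is zero, since $k^\times$ is divisible. Thus periods depend on the $h_i$ only up to scalars.

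For $x\in k^3\setminus\{0\}$ define $\Lambda(x_1,x_2,x_3)=\per(I(v_1,v_2,v_3);h_0,h_1)$, where the $v_i$ form a basis, $h_0(v_i)=1$ and $h_1(v_i)=x_i$. Put $\Lambda(0,0,0)=0$. For any word $\eta=\sum c_{v_1v_2v_3}[v_1|v_2|v_3]$ on any space $U$, and $h_0,h_1\in U^*$, define
\[
\lc\eta;h_0,h_1\rc=\sum c_{v_1v_2v_3}\,\Lambda\Big(\frac{h_1(v_1)}{h_0(v_1)},\frac{h_1(v_2)}{h_0(v_2)},\frac{h_1(v_3)}{h_0(v_3)}\Big),
\]
omitting the monomials in which some $h_0(v_i)$ vanishes. This bracket has the following properties.

\smallskip
\noindent$\bullet$ It is unchanged by scaling the $h_i$, and $\lc\phi_*\eta;h_0,h_1\rc=\lc\eta;\phi^*h_0,\phi^*h_1\rc$.

\noindent$\bullet$ For $\omega\in\cS_3$ and $h_0,h_1\in X$ it equals $\per(\omega;h_0,h_1)$. This follows from Lemma~\ref{decomp} with $h=h_0$.

\noindent$\bullet$ It vanishes on null words. Indeed $\Lambda(x,x,x)=0$, and the vanishing of the periods of $v_1\sh I(v_2,v_3)$ gives
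\[
\Lambda(x_1,x_2,x_3)+\Lambda(x_2,x_1,x_3)+\Lambda(x_2,x_3,x_1)=0.
\]

Call a nonzero $h\in U^*$ \emph{regular} for $\eta$ if $\eta^h$ is null.

\begin{lemma}\label{add}
If $\eta$ is integrable and $h_0,h_1,h_2$ are regular for it, then
\[
\lc\eta;h_0,h_1\rc+\lc\eta;h_1,h_2\rc=\lc\eta;h_0,h_2\rc.
\]
\end{lemma}

\begin{proof}
It suffices to prove
\[
\lc\eta;h_0,h_1\rc+\lc\eta;h_1,h_2\rc-\lc\eta;h_0,h_2\rc=\lc\eta^{h_2};h_0,h_1\rc-\lc\eta^{h_1};h_0,h_2\rc.
\]
Both sides are linear in $\eta$ and vanish on null words. By Lemma~\ref{decomp} with $h=h_0$, we may therefore assume that $\eta=\phi_*\omega$, with $\omega\in\cS_3$ and $\phi^*h_0\neq0$.

If $\phi^*h_1$ and $\phi^*h_2$ are nonzero, then $\eta^{h_1}=\eta^{h_2}=0$, and the identity is \eqref{cocycle}. If $\phi^*h_1=0$, both sides equal $-\lc\eta;h_0,h_2\rc$. If $\phi^*h_2=0$, both equal $\lc\eta;h_0,h_1\rc$.
\end{proof}

Now let $U$ be the space of linear forms on $\PP^1$ or $\PP^2$. Letters are hyperplanes, and nonzero functionals up to scalars are points. Suppose $D$ and $D'$ are combinations of letters, and let $D_W$, $D'_W$ be their parts in a plane $W\subset U$. The word $[D'|D|D]$ is integrable provided that
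\begin{equation}\label{crit}
\deg(D_W)\,D'_W=\deg(D'_W)\,D_W\qquad\text{for all }W.
\end{equation}

For a nonconstant rational function $f$ on $\PP^1$, define its \emph{symbol}
\[
\sigma(f)=[\,\dv(1-f)\,|\,\dv f\,|\,\dv f\,],
\]
and put $\sigma(f)=0$ for constant $f$. Symbols are integrable by \eqref{crit}. Every point of $\PP^1$ is regular for them, since it lies on only one letter. With $t$ the coordinate, set
\[
\Li(x)=\lc\sigma(t);0,x\rc\in M\qquad(x\in\PP^1).
\]
Call $f$ \emph{good} if
\begin{equation}\label{good}
\lc\sigma(f);p,q\rc=\Li(f(q))-\Li(f(p))
\end{equation}
for all $p,q\in\PP^1$. Call it \emph{almost good} if this holds for all $p,q$ outside a finite set. Constants are good. So are functions of degree one, by Lemma~\ref{add} and invariance under linear maps.

\begin{lemma}\label{span}
The values of $\Li$ span $M$.
\end{lemma}

\begin{proof}
The values $\Lambda(x,y,z)=\lc[x|y|z];\infty,0\rc$, for $x,y,z\in k$, span $M$. Monomials containing the letter $\infty$ do not contribute to this bracket. So it suffices to show that symbols of functions of degree one span all words on $\PP^1$, modulo null words and such monomials.

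For $x\neq y$, the function $(t-x)/(y-x)$ gives $[y|x|x]$. This accounts for all monomials with a repeated letter. For distinct $x,y,z$, take the function with values $0,\infty,1$ at $x,y,z$. Up to monomials with a repeated letter, its symbol is $-[z|x|y]-[z|y|x]\equiv[x|z|y]$.
\end{proof}

\begin{prop}\label{two}
Functions of degree two are good.
\end{prop}

\begin{proof}
On $\PP^2$ consider
\[
F=\frac{x(z+y)}{y(z+x)},\qquad 1-F=\frac{z(y-x)}{y(z+x)}.
\]
This is the pencil of conics through four \emph{base points} in general position. Its fibres over $0,1,\infty$ consist of the six lines joining them. Define $\sigma(F)$ by the same formula as before.

The planes $W\subset U$ correspond to the points $p\in\PP^2$. At a base point, the parts of $\dv F$ and $\dv(1-F)$ through $p$ both have degree zero. Any other point lies on at most one of the three fibres, so there the two parts are multiples of one divisor. Hence $\sigma(F)$ is integrable by \eqref{crit}, and all points other than the base points are regular for it by Lemma~\ref{null}.

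We claim that
\begin{equation}\label{plane}
\lc\sigma(F);p,q\rc=\Li(F(q))-\Li(F(p))
\end{equation}
whenever $p$ and $q$ are not base points. Suppose first that they lie on a line through a base point. If this is not one of the six lines, $F$ restricts to a function of degree at most one, and $\sigma(F)$ restricts to its symbol. So \eqref{plane} holds. If it is one of the six, $F$ is constant on it. The restrictions of $\dv F$ and $\dv(1-F)$, with that line deleted, are then equal, or one of them is zero. So $\sigma(F)$ restricts to a null word, and both sides of \eqref{plane} vanish. Any two points other than base points can be joined by a chain of such lines, with no junction at a base point. The claim follows from Lemma~\ref{add}.

It remains to show that every $f$ of degree two is the restriction of $F$ to a line missing the base points. Write $f=A/B$ with coprime binary quadratic forms. We can factor
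\[
A=xA_1,\qquad B=yB_1,\qquad A-B=(x-y)C_1
\]
into linear forms, with $x,y$ independent. Then $x(A_1-C_1)=y(B_1-C_1)$. So $A_1=C_1+\lambda y$ and $B_1=C_1+\lambda x$ for a scalar $\lambda$, which is nonzero because $A$ and $B$ are coprime. The line $z=C_1/\lambda$ is as required.
\end{proof}

\section{Lowering the degree}
Let $t_1,\dots,t_4$ be elements of a field, different from $0$ and $1$, with product $1$. Consider the formal sum of $22$ terms
\begin{align*}
\cR(t_1,\dots,t_4)=\sum_i\{t_i\}&+\sum_{i\neq j}\Big\{\frac{1-t_i}{1-t_j^{-1}}\Big\}\\
&-\sum_{j=2}^4\{t_1t_j\}-\sum_{j=2}^4\Big\{\frac{(1-t_1)(1-t_j)}{(1-t_r^{-1})(1-t_s^{-1})}\Big\},
\end{align*}
where $\{1,j,r,s\}=\{1,2,3,4\}$ in the last sum. Extend $\sigma$ and $\Li$ linearly to formal sums. The next lemma is Goncharov's relation \cite{Go}, in the form of \cite[\S3.1]{Ga}; we include the check.

\begin{lemma}\label{gonch}
If the $t_i$ are rational functions on $\PP^1$, then $\sigma(\cR)$ is null.
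\end{lemma}

\begin{proof}
For an argument with divisor $f$, let $w$ be the divisor of one minus that argument. By Lemma~\ref{null} we need $\sum\pm(w\wedge f)\otimes f=0$. We prove this over $\Z$, and may do so after tensoring with $\mathbb Q$.

Write the divisors of $t_i$, $1-t_i$ and $1-t_it_j$ as
\[
\tau_i,\qquad \mu_i+\tfrac12\tau_i,\qquad \lambda_{ij}+\tfrac12(\tau_i+\tau_j).
\]
Then $\sum\tau_i=0$, and $\lambda_{ij}=\lambda_{rs}$ for complementary pairs. If $t_it_j=1$, put $\lambda_{ij}=0$; it then occurs only in terms whose argument is $1$, and these contribute zero. Let $\mu=\sum\mu_i$. Factoring one minus each argument gives, for the four types of term,
\[
\begin{array}{c|c}
f& w-\frac12f\\[2pt]\hline
\tau_i&\mu_i\\
\mu_i-\mu_j+\frac12(\tau_i+\tau_j)&\lambda_{ij}-\frac12(\mu_i+\mu_j)+\frac14(\tau_i-\tau_j)\\
\tau_1+\tau_j&\lambda_{1j}\\
\mu_1+\mu_j-\mu_r-\mu_s&\lambda_{1r}+\lambda_{1s}-\frac12\mu
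\end{array}
\]
Regard these symbols as coordinates, subject to the relations above. The required identity says that the form $\Omega=\sum\pm f^2\,d(w-\frac12f)$ is closed. The coefficient of each $d\lambda_{ij}$ vanishes by the parallelogram law, and the remaining terms give
\[
\Omega=d\Big(\sum_i\mu_i\tau_i^2-\tfrac14\mu\sum_i\tau_i^2-\tfrac43\sum_i\mu_i^3+\mu\sum_i\mu_i^2-\tfrac16\mu^3\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{const}
For $t_i\in k\setminus\{0,1\}$ with product $1$, the element $\Li(\cR(t_1,\dots,t_4))$ of $M$ is independent of the $t_i$.
\end{lemma}

\begin{proof}
Replace a pair $(t_i,t_j)$ by $(tt_i,t_j/t)$. All $22$ arguments become functions of $t$ of degree at most two. By Proposition~\ref{two} and Lemma~\ref{gonch}, $\Li(\cR)$ is constant along this family. Starting from any point and moving the pairs $(1,2)$, $(2,3)$, $(3,4)$ in turn, one reaches a dense open subset of the irreducible variety $\prod t_i=1$. Any two such subsets meet.
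\end{proof}

\begin{prop}\label{lower}
Let $f$ be a rational function of degree $d\geq3$. There are rational functions $t_1,\dots,t_4$, different from $0$ and $1$ and with product $1$, such that $t_1t_2=f$ and the other $21$ arguments of $\cR(t_1,\dots,t_4)$ have degree less than $d$.
\end{prop}

\begin{proof}
Write $f=A/B$ with coprime binary forms of degree $d$, and put $C=A-B$. The forms $A,B,C$ are pairwise coprime. Let $d=2m+\epsilon$ with $\epsilon\in\{0,1\}$.

\textsl{Factorizations.} Choose a factor $C_1$ of $C$ of degree $c=m+\epsilon$, and write $C_1=EC_1'$, where $C_1'$ has degree $c'=m$. Factor $A=\prod A_{ij}$ and $B=\prod B_{ij}$, for $i,j\in\{0,1\}$, into forms of the following degrees. Here $e\in\{0,1\}$ is congruent to $m+\epsilon+1$ modulo $2$.
\[
\begin{array}{c|c|c}
&(a_{11},a_{10},a_{01},a_{00})&(b_{11},b_{10},b_{01},b_{00})\\\hline
\epsilon=1&(e,\ m,\ m,\ 1-e)&(m,\ 0,\ 1,\ m)\\
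\epsilon=0&(e,\ m-e,\ m-e,\ e)&(m-2e,\ e,\ e,\ m)
\end{array}
\]
Write $A_{i*}=A_{i0}A_{i1}$ and $A_{*j}=A_{0j}A_{1j}$, and likewise for $B$. Let $a,b,a',b'$ be the degrees of $A_{1*},B_{1*},A_{*1},B_{*1}$. Put
\[
\nu=\tfrac12(a+b+c-1),\qquad\nu'=\tfrac12(a'+b'+c'-1).
\]
Both equal $(3m+e)/2$ if $\epsilon=1$, and $(3m-e-1)/2$ if $\epsilon=0$. So they are integers. Since $d\geq3$, the table gives
\begin{equation}\label{num}
\begin{gathered}
a,b,c\leq\nu\leq d-1,\qquad a',b',c'\leq\nu'\leq d-1,\\
a_{ij},b_{ij}\leq m,\qquad a_{10}+a_{01}+b_{10}+b_{01}=d.
\end{gathered}
\end{equation}
We use nothing else about the table. The last equation and $c+c'=d$ imply
\begin{equation}\label{sum}
\nu+\nu'=d-1+a_{11}+b_{11}.
\end{equation}

\textsl{Interpolation.} Pairs of forms $(P,Q)$ of degrees $\nu-a$ and $\nu-b$ form a space of dimension $c+1$. Divisibility by $C_1$ imposes $c$ linear conditions. So there is a nonzero pair with
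\[
A_{1*}P-B_{1*}Q=C_1R,\qquad\deg R=\nu-c.
\]
Now $B_{1*}(A_{0*}Q-B_{0*}P)=CP-A_{0*}C_1R$, and $B_{1*}$ is prime to $C_1$. Hence
\[
A_{0*}Q-B_{0*}P=C_1\bar R,\qquad\deg\bar R=d-1-\nu.
\]
None of $P,Q,R,\bar R$ is zero. Otherwise we would have, respectively, $C_1\mid Q$, $C_1\mid P$, $B_{1*}\mid P$ or $A_{0*}\mid P$, with the dividend nonzero. By \eqref{num} and $a+b+c=2\nu+1$, the dividend has too small a degree in each case.

Put
\[
u=\frac{A_{1*}P}{B_{1*}Q},\qquad\bar u=\frac fu=\frac{A_{0*}Q}{B_{0*}P}.
\]
Neither is $0$ or $1$. In the same way, starting from $A_{*1},B_{*1},C_1'$, obtain forms $P',Q',R',\bar R'$ and functions $v$ and $\bar v=f/v$. We take
\[
(t_1,t_2,t_3,t_4)=(u,\ \bar u,\ 1/v,\ 1/\bar v).
\]

\textsl{Degrees.} The construction has three symmetries. Interchanging the values $0,1$ of the first index, together with $P\leftrightarrow Q$ and $R\leftrightarrow\bar R$, exchanges $u$ and $\bar u$ and replaces $\nu$ by $d-1-\nu+c$. The second index acts likewise on $v$ and $\bar v$. Interchanging $A$ and $B$ inverts $f,u,v$. Each symmetry preserves \eqref{num}.

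Up to these symmetries and inversion, the $21$ arguments are those in the table below. The first two rows also stand for their analogues with $v$ in place of $u$. The second column is correct up to sign. The third is the common degree of its numerator and denominator, computed with \eqref{num} and \eqref{sum}. The fourth counts the arguments of each kind.
\[
\renewcommand{\arraystretch}{2.2}
\begin{array}{c|c|c|c}
u&\dfrac{A_{1*}P}{B_{1*}Q}&\nu&4\\
\dfrac{1-u}{1-1/\bar u}&\dfrac{A_{0*}R}{B_{1*}\bar R}&d-1+b-\nu&4\\
\dfrac{1-u}{1-v}&\dfrac{EB_{01}RQ'}{B_{10}R'Q}&d-1+a_{11}-m&8\\
\dfrac uv&\dfrac{A_{10}B_{01}PQ'}{A_{01}B_{10}P'Q}&d-1&2\\
\dfrac{(1-u)(1-\bar u)}{(1-v)(1-\bar v)}&\dfrac{E^2R\bar RP'Q'}{R'\bar R'PQ}&d-2+\epsilon&1\\
\dfrac{(1-u)(1-1/\bar v)}{(1-1/\bar u)(1-v)}&\dfrac{A_{01}B_{01}R\bar R'}{A_{10}B_{10}\bar RR'}&d-1&2
\end{array}
\]
By \eqref{num}, every entry of the third column is at most $d-1$. Common factors can only lower the degrees further.
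\end{proof}

\begin{cor}\label{all}
Every rational function is almost good.
\end{cor}

\begin{proof}
Use induction on the degree, starting from Proposition~\ref{two}. For $f$ of degree at least three, let $f_1,\dots,f_{21}$ be the other arguments in Proposition~\ref{lower}. They are almost good. By Lemma~\ref{gonch}, $\sigma(f)\equiv\sum\pm\sigma(f_i)$. By Lemma~\ref{const}, the difference $\Li(f(p))-\sum\pm\Li(f_i(p))$, with the same signs, is constant for $p$ outside a finite set. So \eqref{good} holds for $f$ outside a finite set.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $f=t^l$. Its divisor is divisible by $l$, so $\sigma(f)=0$. By Corollary~\ref{all}, $\Li(p^l)$ is constant for $p$ outside a finite set. Since $k$ is algebraically closed, $\Li$ takes only finitely many values. By Lemma~\ref{span}, $M$ is finite.
\end{proof}

This completes the proof of Theorem A.

\section{The big picture}\label{big}
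Lemmas~\ref{row} and~\ref{descend}, with Theorem B, show that Friedlander's conjecture for all $GL_m$ in all degrees is equivalent to the finiteness of all the groups $H_j(GL_m,\cS_m)$. The case $j=0$ is in \cite{GKR}. The case $(m,j)=(2,1)$ corresponds to the dilogarithm, and $(3,1)$, proved here, to the trilogarithm.

To reach degree $5$ for $SL_2$ it would suffice to treat $(m,j)=(3,2)$. To remove the exceptions in degree $4$ it would suffice, by Lemma~\ref{row}(i), to prove that $H_0(G,\cS_G)$ is finite in type $G_2$, and in type $B_2$ in characteristic $2$. I have not been able to prove either statement, nor to find an analogue of Proposition~\ref{lower} in weight four.

\begin{thebibliography}{99}
\bibitem{Be} T. Beke, \emph{Isoperimetric inequalities and the Friedlander--Milnor conjecture}, arXiv:math/0403426.
\bibitem{Ca} J.-L. Cathelineau, \emph{Homology stability for orthogonal groups over algebraically closed fields}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 487--517.
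\bibitem{CRR} S. Charlton, D. Radchenko and D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, preprint, 2025.
\bibitem{DS} J. L. Dupont and C.-H. Sah, \emph{Scissors congruences, II}, J. Pure Appl. Algebra \textbf{25} (1982), 159--195.
\bibitem{FM} E. M. Friedlander and G. Mislin, \emph{Cohomology of classifying spaces of complex Lie groups and related discrete groups}, Comment. Math. Helv. \textbf{59} (1984), 347--361.
\bibitem{GKR} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.
\bibitem{Ga} H. Gangl, \emph{Functional equations for higher logarithms}, arXiv:math/0207222.
\bibitem{Go} A. B. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. \textbf{114} (1995), 197--318.
\bibitem{Kn} K. P. Knudson, \emph{Homology of linear groups}, Progr. Math. 193, Birkh\"auser, 2001.
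\bibitem{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.
\bibitem{Mi} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. \textbf{58} (1983), 72--85.
\bibitem{Mz} B. Mirzaii, \emph{Homology of $GL_n$ over algebraically closed fields}, arXiv:math/0703337.
\bibitem{Mo} F. Morel, \emph{On the Friedlander--Milnor conjecture for groups of small rank}, Current Developments in Mathematics 2010, Int. Press, 2011, 45--93.
\bibitem{RW} A. Rahm and M. Wendt, \emph{On Farrell--Tate cohomology of $SL_2$ over $S$-integers}, arXiv:1411.3542.
\bibitem{Sa} C.-H. Sah, \emph{Homology of classical Lie groups made discrete, III}, J. Pure Appl. Algebra \textbf{56} (1989), 269--312.
\bibitem{S1} A. A. Suslin, \emph{On the $K$-theory of algebraically closed fields}, Invent. Math. \textbf{73} (1983), 241--245.
\bibitem{S2} A. A. Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra \textbf{34} (1984), 301--318.
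\bibitem{S3} A. A. Suslin, \emph{Homology of $GL_n$, characteristic classes and Milnor $K$-theory}, Lecture Notes in Math. 1046, Springer, 1984, 357--375.
\bibitem{Wo} Z. Wojtkowiak, \emph{The basic structure of polylogarithmic functional equations}, Structural properties of polylogarithms, Amer. Math. Soc., 1991, 205--231.
\end{thebibliography}

\end{document}
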